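\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{{\mathbb R}}
\newcommand{\XX}{{\cal X}}
\newcommand{\dd}{{\textup d}}
\newcommand{\diver}{\mathop{\rm div}\nolimits}

\theoremstyle{plain}
\newtheorem*{mtheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{op}{Open problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Travelling waves and small-time global controllability\\ of viscous conservation laws}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a scalar viscous conservation law on an interval, with the Dirichlet boundary condition, a given external force, and a control localised in an inner subinterval. We show that every initial state can be steered exactly to every trajectory in an arbitrarily short time if and only if no travelling wave of the equation blows up. When the control region touches an endpoint, only blow-up in one direction matters. The flux is an arbitrary $C^2$ function, subject to no condition of growth, sign, or convexity. We deduce the small-time global null controllability of a large class of multidimensional conservation laws by a force acting near the boundary.
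\end{abstract}

\tableofcontents
\setcounter{section}{-1}

\section{Introduction}
Which viscous conservation laws can be controlled from arbitrarily large data in an arbitrarily short time? We give a complete answer in one space dimension, and we describe that case first. On the interval $I=(0,1)$, consider the problem
\begin{gather}
\p_tu+\p_xA(u)-\nu\p_x^2u=h(t,x)+\eta(t,x),\label{intro-PDE}\\
u(t,0)=u(t,1)=0,\qquad u(0,x)=u_0(x).\label{intro-BC}
\end{gather}
Here $\nu>0$, the flux~$A$ belongs to~$C^2(\R)$, the force~$h$ is a given H\"older-continuous function, and~$\eta$ is a bounded control vanishing outside an interval $\Pi=(a,b)$, where $0\le a<b\le1$. By a {\it trajectory\/} we mean a solution~$\hat u\in\XX^\gamma$ of the problem with $\eta\equiv0$ (see Notation below). We say that~\eqref{intro-PDE} is {\it globally exactly controllable in small time\/} if, for any $T>0$, any trajectory~$\hat u$ on~$[0,T]$, and any $u_0\in L^\infty(I)$, there is a control for which $u(T)=\hat u(T)$.

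A function $V(x+ct)$ solves the unforced equation exactly when its profile satisfies $\nu V'=A(V)+cV+c_0$ for some constant~$c_0$. This motivates the following condition on a function $f\in C^2(\R)$.

\begin{itemize}
\item[\bf(W)]\sl
For any $c,c_0\in\R$, every solution of the equation
\begin{equation}\label{wave}
V'(y)=f(V(y))+cV(y)+c_0
\end{equation}
with an initial condition at $y=0$ exists for all $y\ge0$.
\end{itemize}
Set $f_\pm(v)=\pm f(\pm v)$. Condition~(W) fails if and only if, for one of the two signs and some $c>0$, the function $f_\pm(v)+cv$ is positive for large~$v$ and its reciprocal is integrable at~$+\infty$. In particular, (W) is not affected when~$f$ is multiplied by a positive number.

\begin{mtheorem}
Equation~\eqref{intro-PDE} is globally exactly controllable in small time if and only if both of the following properties hold:
\begin{itemize}
\item[\rm(i)] either $a=0$, or $A$ satisfies~{\rm(W)};
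\item[\rm(ii)] either $b=1$, or $-A$ satisfies~{\rm(W)}.
\end{itemize}
Thus, when $\overline\Pi\subset I$, it is necessary and sufficient that every travelling wave be defined on the whole line.
\end{mtheorem}

The criterion involves neither~$\nu$, nor~$h$, nor the size of~$\Pi$. Here are some of its consequences.

\begin{itemize}
\item
The equation is controllable from any interval under the Osgood condition $\int_1^\infty(v+|A(\pm v)|)^{-1}\dd v=\infty$, imposed for both signs. For $\overline\Pi\subset I$, the fluxes $u\log^p(2+u^2)$ and $\sqrt{1+u^2}\,\log^p(2+u^2)$ give controllable equations exactly when $p\le1$. Fast growth alone is no obstruction: the flux $e^{u^2}\sin u$ also gives a controllable equation.
\item
The equation $\p_tu+\p_x(u^3)=\p_x^2u$ is controllable in small time from $\Pi=(0,b)$. By restriction, it is null controllable in small time by a single Dirichlet control at the left endpoint. The same is true for the flux $|u|^{p-1}u$ with any $p>2$.
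\item
In any dimension, an unforced conservation law with superlinear flux is globally null controllable in small time from a neighbourhood of the boundary, provided that the component of the flux in one direction satisfies~(W); see Theorem~\ref{t-multi}. This covers the multidimensional Burgers equation, whose flux is $(\frac{u^2}2,\frac{u^3}{3},\dots,\frac{u^{d+1}}{d+1})$, for all $d\ge2$.
\end{itemize}

Most earlier results concern the Burgers flux $A(u)=\frac12u^2$. Fursikov and Imanuvilov~\cite{FI95,FI96} proved local exact controllability and found the first obstruction to global controllability; see also D\'\i az~\cite{diaz}. Fern\'andez-Cara and Guerrero~\cite{FG} estimated the minimal time, and Guerrero and Imanuvilov~\cite{GI} showed that it remains positive with two boundary controls. Global controllability in a sufficiently large time was established by Coron~\cite{coron-open} and Shirikyan~\cite{shirikyan}. Djurdjevac and Shirikyan~\cite{DS}, whose paper is our starting point, stabilised arbitrary trajectories of a multidimensional conservation law by a one-dimensional force, under a sign condition on the flux, and asked about exact controllability when the growth of the flux is unrestricted. In large time their question has a short answer (see Remark~\ref{r-large}), and it is in small time that the flux plays a role.

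We are aware of two types of positive global results in small time. Chapouly~\cite{chapouly}, Marbach~\cite{marbach}, and Robin~\cite{robin} use, together with boundary controls, a spatially constant force that acts on the entire interval. Robin treats the fluxes $|u|^{p-1}u$ with $p>\frac32$, and our second example shows that this force can be dispensed with when $p>2$. For localised controls, the method of Carleman estimates and fixed points~\cite{FZ,IY,DFGZ} requires almost linear growth; the theorem of Doubova, Fern\'andez-Cara, Gonz\'alez-Burgos, and Zuazua~\cite{DFGZ} covers the case $A'(u)=o(\log^{1/2}|u|)$.

Our proof uses Carleman estimates only through the standard local result. The control creates many sign changes of $u-\hat u$ and is tuned so that none of them disappears. We then show, for any flux, that a difference retaining~$N$ sign changes must be exponentially small in~$N^2$. The ingredients that we borrow are Sturm's theory of zeros~\cite{matano,angenent}, the counting argument familiar from Chebyshev systems~\cite{KS}, and a variant of Moser's logarithmic estimate~\cite{moser}. The link between the number of zeros and the rate of decay is classical for linear equations~\cite{CLM}. Le~Balc'h~\cite{lebalch} used a large control to impose a sign on the solution of a semilinear heat equation. The necessity of~(W) is a barrier argument of the kind found in~\cite{diaz,AT}, and the multidimensional result is an instance of Coron's return method~\cite{coron-book}.

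Two natural questions are not settled here.

\begin{op}
Let $d\ge2$ and let the control region be an arbitrary open set compactly contained in the domain. By Theorem~\ref{t-main}, small-time global controllability requires every component $\langle A,e\rangle$ of the flux to satisfy~(W). Is this condition sufficient?
\end{op}

\begin{op}
In one dimension, suppose the control acts near both endpoints. It is then sufficient that one of the functions~$\pm A$ satisfy~(W). Is this also necessary? The result of~\cite{GI} is the case of the Burgers flux.
\end{op}

Section~\ref{s-prelim} contains the consequences of the maximum principle that we need. The main results are stated and proved in Section~\ref{s-control}, and two known results are recalled in the appendix.

\subsubsection*{Notation}
Throughout, $D\subset\R^d$ is a bounded connected domain with $C^3$ boundary, and $\gamma\in(0,1)$ is fixed. On a closed cylinder, $C^{1,2}$ consists of the functions that are once continuously differentiable in~$t$ and twice in~$x$. The symbol $C^{\gamma/2,\gamma}$ stands for the parabolic H\"older space, and~$\XX^\gamma$ for the functions of class~$C^{1,2}$ whose derivatives in question belong to~$C^{\gamma/2,\gamma}$. The {\it parabolic boundary\/} of a rectangle $[t_1,t_2]\times[0,L]$ is the union of its bottom $\{t=t_1\}$ and its two lateral sides. We write $v^+=\max\{v,0\}$, and $A_\sigma(v)=\sigma A(\sigma v)$ for $\sigma=\pm1$.

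\section{Preliminaries on viscous conservation laws}
\label{s-prelim}

\subsection{Initial-boundary value problems}
Let $A\in C^2(\R,\R^d)$ and $h\in C^{\gamma/2,\gamma}$. We consider the problem
\begin{equation}\label{PDE}
\p_tu+\diver A(u)-\Delta u=h+\eta,\qquad u\bigr|_{\p D}=0,\qquad u(0)=u_0.
\end{equation}
Rescaling time or space multiplies the flux by a positive constant. Hence nothing is lost by taking $\nu=1$, and we can prescribe the diameter of~$D$.

We use the following standard facts; see~\cite[Chapters~III--V]{LSU}. For bounded~$u_0$ and~$\eta$, problem~\eqref{PDE} has a unique bounded weak solution. This remains true for bounded Dirichlet data that are piecewise continuous in time. The maximum and comparison principles hold, and the $L^1$ distance between two solutions with the same force and boundary values does not increase. As solutions are bounded, the linear regularity theory applies to them. In particular, if $\eta\equiv0$, then the solution of~\eqref{PDE} belongs to~$C^2(\overline D)$ for $t>0$. If also $h\equiv0$, then
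\begin{equation}\label{smoothing}
\|u(t)\|_{L^\infty}\le C_d\,t^{-d/2}\|u_0\|_{L^1},
\end{equation}
where $C_d$ depends only on~$d$. Indeed, the convective term vanishes in all the~$L^p$ energy identities, so that the Nash--Moser proof for the heat equation applies; cf.~\cite{EZ}.

Until the end of Section~\ref{ss-existence}, we take $d=1$ and $0<L\le1$, and we fix a solution $\hat u\in\XX^\gamma$ of the equation
\begin{equation}\label{1D}
\p_tu+\p_xA(u)-\p_x^2u=h,\qquad 0<x<L,
\end{equation}
such that $\hat u(t,0)=0$. We shall study~\eqref{1D} with the boundary conditions
\begin{equation}\label{1D-BC}
u(t,0)=0,\qquad u(t,L)=\hat u(t,L)+g(t),
\end{equation}
where $g$ is continuous and piecewise smooth, and with $C^2$ initial data taking the same boundary values. Then $u$ and~$\p_xu$ are continuous on the closed rectangle and depend continuously on the data. Moreover, $u$ is of class~$C^{1,2}$ in the interior, and on $(t_1,t_2]\times[0,L]$ whenever~$g$ is smooth on~$[t_1,t_2]$.

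The difference $z=u-v$ of two solutions of~\eqref{1D} satisfies the equations
\begin{align}
\p_tz-\p_x^2z+\p_x(\beta z)&=0,& \beta&=\textstyle\int_0^1A'(v+\theta z)\,\dd\theta,\label{div-form}\\
\p_tz-\p_x^2z+A'(u)\p_xz+\beta_0z&=0,& \beta_0&=\p_xv\textstyle\int_0^1A''(v+\theta z)\,\dd\theta.\label{nondiv-form}
\end{align}
Unless stated otherwise, $v=\hat u$. We denote by $K>0$ any common upper bound for $|\hat u|$, $|\p_t\hat u|$, $|\p_x\hat u|$, $|A(\hat u)|$, and~$|h|$, and we set
$$
M=1+\max_{|k|\le K+1}\bigl(|A'(k)|+K|A''(k)|\bigr),\qquad T_0=M^{-1}\log2.
$$
Thus $|\beta|\le M$ and $|\beta_0|\le M-1$ wherever $|z|\le1$. Replacing $(u,\hat u,h,A)$ by $(-u,-\hat u,-h,A_-)$ preserves Eq.~\eqref{1D}, the numbers~$K$ and~$M$, and Condition~(W). It will therefore suffice to treat one of two signs.

\subsection{Descending paths}
A {\it descending path\/} is a broken line made of finitely many segments parallel to the axes, along which~$t$ does not increase. The next lemma is a form of the maximum principle.

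\begin{lemma}\label{l-path}
Let $v$ be continuous on $[t_1,t_2]\times[0,L]$ and of class~$C^{1,2}$ in $(t_1,t_2]\times(0,L)$, and let $\lambda(t)$ be a positive~$C^1$ function. Suppose that $\p_tv<\lambda'$ at every point of $(t_1,t_2]\times(0,L)$ at which $v=\lambda$ and $v(t,\cdot)$ has a local maximum. If $v(t_2,x_2)\ge\lambda(t_2)$, then a descending path in the set $G=\{v>\lambda/2\}$ joins $(t_2,x_2)$ to the parabolic boundary.
\end{lemma}

\begin{proof}
Let $S$ be the set of points at which $v\ge\lambda$ and which can be reached from~$(t_2,x_2)$ by a descending path in~$G$. Suppose that~$S$ misses the parabolic boundary, and let~$t_*$ be the infimum of~$t$ on~$S$. Since~$G$ is relatively open, a limit point $(t_*,\bar x)$ of~$S$ belongs to~$S$, so that $t_*>t_1$. On the component of $G\cap\{t=t_*\}$ containing~$\bar x$, the function~$v$ attains its maximum at some point~$x'$. Then $(t_*,x')\in S$, and hence~$x'$ is an interior point of local maximum. At this point either $v>\lambda$, or $v=\lambda$ and $\p_t(v-\lambda)<0$. In both cases $(t_*-\e,x')\in S$ for small $\e>0$, which is a contradiction.
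\end{proof}

\begin{corollary}\label{c-path}
Let $u$ solve~\eqref{1D} on $[t_1,t_2]\times[0,L]$, let $z=u-\hat u$, and let $\sigma=\pm1$.
\begin{itemize}
\item[\rm(a)] If $t_2-t_1\le\log2$, $R\ge K$, and $\sigma u(t_2,x_2)\ge4R$, then a descending path in $\{\sigma u>R\}\subset\{\sigma z>0\}$ joins $(t_2,x_2)$ to the parabolic boundary.
\item[\rm(b)] If $t_2-t_1\le T_0$, $0<R\le\frac14$, and $\sigma z(t_2,x_2)\ge4R$, then there is such a path in $\{\sigma z>R\}$.
\end{itemize}
\end{corollary}

\begin{proof}
At a local maximum of~$\sigma u$ we have $\sigma\p_tu\le K$, so that Lemma~\ref{l-path} applies with $\lambda=4Re^{t-t_2}$. For~(b), use~\eqref{nondiv-form} and $\lambda=4Re^{M(t-t_2)}$.
\end{proof}

\subsection{Counting the zeros}
Given $s_0<s_1<\dots<s_n$, we call {\it arcs\/} the functions
\begin{equation}\label{arcs}
\varphi_i(t)=\sin\Bigl(\pi\,\frac{t-s_{i-1}}{s_i-s_{i-1}}\Bigr)\quad\mbox{for $t\in[s_{i-1},s_i]$},
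\end{equation}
extended by zero outside $[s_{i-1},s_i]$.

\begin{lemma}\label{l-zeros}
Let $n\ge0$ and $s_n<s_*\le s_0+T_0$. Let $u$ and~$v$ solve~\eqref{1D}, \eqref{1D-BC} on~$[s_0,s_*]$, with boundary controls that are linear combinations of $\varphi_1,\dots,\varphi_n$. Suppose that $z=u-v$ is not identically zero and that $z(s_0)$ does not change sign.
\begin{itemize}
\item[\rm(a)] For $s_n<t\le s_*$, the function $z(t)$ has at most~$n$ zeros in~$(0,L)$, and at most $n-1$ if $z(s_0)=0$.
\item[\rm(b)] Suppose that $v=\hat u$, $z(s_0)\ge0$, and $z(s_*)$ has~$n$ zeros in~$(0,L)$. Then, for $s_n<t<s_*$, the function $z(t)$ has exactly $n+2$ zeros in~$[0,L]$, all of them simple. Between the first two of them, $|z(t)|\le5\rho$, where $\rho=K+\|u(s_0)\|_{L^\infty}$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $z(t,L)=\sum_i\xi_i\varphi_i(t)$. Let~$i$ be the last index with $\xi_i\ne0$, and let $i=0$ if there is none. Then $z(s_i)\not\equiv0$. For $i=0$, this follows from uniqueness. For $i\ge1$, the relation $z(s_i)\equiv0$ and Eq.~\eqref{nondiv-form} would force the left derivative $\xi_i\varphi_i'(s_i)$ to vanish. Applying Proposition~\ref{p-angenent} on each of the subsequent intervals, we see that, for $t>s_n$, the number of zeros of~$z(t)$ is finite and non-increasing, and that all zeros are simple outside a discrete set of times. It thus suffices to prove~(a) at a time when the zeros are simple.

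Let $z(t)$ have~$k$ simple zeros in~$(0,L)$, and choose a point in each of the $k+1$ nodal intervals. Apply Lemma~\ref{l-path} to~$\pm z$, with~$\lambda$ a small multiple of~$e^{\kappa t}$ and $\kappa>\sup|\beta_0|$. It joins each point to the parabolic boundary by a path on which~$z$ keeps its sign. Consecutive paths cannot meet. Their first points on the parabolic boundary are therefore ordered: along the bottom from left to right, and then up the right side. These points lie on the bottom or on the arcs, and~$z$ does not change sign on any one of these $n+1$ pieces. So they lie on different pieces, whence $k\le n$. If $z(s_0)=0$, then the bottom is excluded, and $k\le n-1$.

In case~(b), the number of zeros is constant, and they are simple by Proposition~\ref{p-angenent}. All $n+1$ pieces are now used, so the first path ends on the bottom, and $z(t)>0$ on the first nodal interval. If $u\ge4\rho$ at a point of that interval, then Corollary~\ref{c-path}(a) lets us choose the first path in $\{u>\rho\}$. This is impossible, because that set does not meet the bottom.
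\end{proof}

\section{Global controllability in small time}
\label{s-control}

\subsection{Formulation of the main results}
We consider problem~\eqref{PDE} with bounded controls vanishing outside an open set $\Pi\subset D$. The Main Theorem is contained in the following result, in which part~(b) is applied with $e=\pm1$.

\begin{theorem}\label{t-main}
\begin{itemize}
\item[\rm(a)] Let $D=(0,1)$ and $\Pi=(a,b)$, and suppose that properties~{\rm(i)} and~{\rm(ii)} of the Main Theorem hold. Then, for any $T>0$, any trajectory~$\hat u$, and any $u_0\in L^\infty(D)$, there is a control for which $u(T)=\hat u(T)$.
\item[\rm(b)] Let $d\ge1$, let $e$ be a unit vector, and let the half-space $\{\langle x,e\rangle\ge a\}$ contain~$\Pi$, but not~$D$. Suppose that $\langle A,e\rangle$ violates~{\rm(W)}. Then, for any trajectory~$\hat u$, there are $u_0\in C_0^\infty(D)$ and $T_*>0$ such that $u(T)\ne\hat u(T)$ for every $T\le T_*$ and every control.
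\end{itemize}
\end{theorem}

\begin{theorem}\label{t-multi}
Let $d\ge1$ and $h\equiv0$, and let $\Pi\supset D\setminus D_0$, where $D_0\subset D$ is compact. Suppose that $A(u)/u$ is unbounded as $|u|\to\infty$ and that $\langle A,e\rangle$ satisfies~{\rm(W)} for at least one unit vector~$e$. Then, for any $T>0$ and $u_0\in L^\infty(D)$, there is a control for which $u(T)=0$.
\end{theorem}

Let us describe the proof of Theorem~\ref{t-main}(a). By local exact controllability and a cut-off argument, it is enough to make $z=u-\hat u$ uniformly small in the boundary control problem~\eqref{1D}, \eqref{1D-BC}. We do this by combining two propositions. The first is the heart of the paper, and it holds for {\it every\/} flux.

\begin{proposition}\label{p-rigidity}
Let $A\in C^2(\R)$, $0<T\le T_0$, and $B>0$. There are $\alpha>0$ and $N_0\ge1$ with the following property. Let $N\ge N_0$, and let $u\in C^{1,2}([0,T]\times[0,L])$ be a solution of~\eqref{1D} such that, for each $t\in[0,T]$, the function $z(t)=u(t)-\hat u(t)$ has exactly $N+1$ zeros
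$$
0=x_0(t)<x_1(t)<\dots<x_N(t)=L,
$$
all of them simple. If $\int_0^{x_1(0)}|z(0,x)|\,\dd x\le B$, then
\begin{equation}\label{rigidity}
\|z(T)\|_{L^\infty}\le e^{-\alpha N^2}.
\end{equation}
\end{proposition}

Nothing is assumed about the size of~$u$ outside the first nodal interval. This is essential, since we shall have no useful bound for the controls. The second proposition produces solutions to which the first applies, and it is the only step of the argument that uses~(W).

\begin{proposition}\label{p-existence}
Let $A$ satisfy~{\rm(W)}, let $0<6T\le T_0$, let~$\hat u$ be defined on~$[0,6T]$, and let $u_0\in C^2([0,L])$ vanish at $x=0$. There is $B>0$ such that, for any $N\ge2$, one can find a continuous piecewise smooth function~$g$ for which the solution of~\eqref{1D}, \eqref{1D-BC} issued from~$u_0$ satisfies the hypotheses of Proposition~\ref{p-rigidity} on the time interval $[4T,5T]$.
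\end{proposition}

The idea behind Proposition~\ref{p-rigidity} is as follows. We call the nodal intervals {\it lobes\/} and measure amplitudes by the distance over which a fast travelling wave climbs from one level to another. On this scale, a lobe cannot exceed its left neighbour by more than its own width, since it would otherwise push that neighbour out of the domain. Moreover, a thin lobe soon falls below its left neighbour. The widths add up to~$L$, so most lobes are thin. Passing from left to right, we find that the losses outweigh the gains, and many lobes are bounded. One of them then decays like~$e^{-cN^2}$, and its smallness spreads to all the others at a cost of~$e^{CN}$.

\subsection{Proof of Proposition~\ref{p-rigidity}}
The curves $x_j(t)$ are of class~$C^1$ by the implicit function theorem. For $1\le j\le N$, let $\sigma_j$ be the sign of~$z$ on the lobe $I_j(t)=(x_{j-1}(t),x_j(t))$; these signs alternate. Define the width and the mass of a lobe, and the flux through a zero, by
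$$
\delta_j(t)=|I_j(t)|,\qquad m_j(t)=\int_{I_j(t)}|z|\,\dd x,\qquad J_j(t)=|\p_xz(t,x_j(t))|.
$$
It follows from~\eqref{div-form} that
\begin{equation}\label{mass}
\dot m_j=-J_{j-1}-J_j.
\end{equation}
Thus the masses do not increase, and $\int_{t_1}^{t_2}J_j\,\dd t$ is bounded by the mass at time~$t_1$ of either lobe adjacent to~$x_j$. For $c>0$ and $\sigma=\pm1$, we set
\begin{equation}\label{mu}
\mu_\sigma(r,R)=\int_r^R\frac{\dd v}{(A_\sigma(v)+cv)^+}\in[0,\infty],
\end{equation}
with the conventions that $1/0=\infty$ and that $\mu_\sigma(r,R)=0$ for $R\le r$.

In the next two lemmas, $[t_1,t_2]$ is a time interval of length~$s$, and~$\bar\delta$ is the mean value of~$\delta_j$ over it. The first lemma deals with large values of~$u$, and the second with small values of~$z$.

\begin{lemma}\label{l-large}
Let $s\le\log2$ and $R>K$, and suppose that $\sigma_ju(t_2,x)\ge4R$ for some $x\in I_j(t_2)$. Then
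\begin{equation}\label{drain}
s\,A_{\sigma_j}(k)\le m_j(t_1)+7k\quad\mbox{for $K\le k\le R$}.
\end{equation}
If, in addition, $j\ge2$, $c\ge7/s$, and $r\ge\max\{K,m_{j-1}(t_1)\}$, then
\begin{equation}\label{push}
\mu_{\sigma_j}(r,R)\le\bar\delta.
\end{equation}
When $m_j(t_2)>8K$, one can take $R=m_j(t_2)/(8\delta_j(t_2))$.
\end{lemma}

\begin{proof}
The last assertion holds because $\max\sigma_ju\ge m_j/\delta_j-K\ge m_j/(2\delta_j)$ on the lobe. Assume that $\sigma_j=1$. The path given by Corollary~\ref{c-path}(a) cannot cross a zero of~$z$. It therefore defines a piecewise constant function $X(t)\in I_j(t)$ on~$[t_1,t_2]$ such that $u>R$ on its graph and on the segments bridging its jumps.

Let $w\ge0$ be a continuous function with compact support in $(K,R)$. Set
$$
w_0=\int w(k)\,\dd k,\qquad w_1=\int k\,w(k)\,\dd k,\qquad \Phi(v)=\int\min\{v,k\}\,w(k)\,\dd k.
$$
Then $\Phi''=-w$, $\Phi(v)=w_0v$ for $v\le K$, $\Phi(v)=w_1$ for $v\ge R$, and $Kw_0\le w_1$. Define
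$$
E(t)=\int_{x_{j-1}}^{X}\Phi(u)\,\dd x+w_1(L-X)-w_0\int_{x_{j-1}}^L\hat u\,\dd x,\qquad
F(t)=\int_{x_{j-1}}^{X}w(u)(\p_xu)^2\,\dd x.
$$
The function~$E$ is continuous at the jumps of~$X$. Since $u\ge\hat u$ on the lobe, we have $0\le E\le2w_1$. When~$E$ is differentiated, the terms containing~$\dot x_{j-1}$ cancel, because $u=\hat u$ at~$x_{j-1}$. Using~\eqref{1D} and the relation $\int_{\hat u}^R\Phi'A'\dd v=\int wA\,\dd v-w_0A(\hat u)$, we get
$$
\dot E=F-w_0J_{j-1}-\int wA\,\dd v+w_0\bigl(A(\hat u)-\p_x\hat u\bigr)\bigr|_{x=x_{j-1}}+\int_{x_{j-1}}^X\Phi'(u)h\,\dd x-w_0\int_{x_{j-1}}^L\p_t\hat u\,\dd x.
$$
The sum of the terms following $\int wA\,\dd v$ is at most $4Kw_0\le4w_1$ in absolute value. Hence
\begin{equation}\label{identity}
\biggl|\int_{t_1}^{t_2}(F-w_0J_{j-1})\,\dd t-s\int wA\,\dd v\biggr|\le6w_1.
\end{equation}

To prove~\eqref{drain}, put $\widetilde\Phi(v)=w_0v-\Phi(v)$. This function is convex and vanishes for $v\le K$, and $0\le\widetilde\Phi(u)\le w_0z$ on the lobe. Therefore
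$$
\frac{\dd}{\dd t}\int_{I_j}\widetilde\Phi(u)\,\dd x=-\int_{I_j}w(u)(\p_xu)^2\dd x+\int_{I_j}\widetilde\Phi'(u)h\,\dd x\le-F+w_1,
$$
so that $\int_{t_1}^{t_2}F\,\dd t\le w_0m_j(t_1)+w_1$. By~\eqref{identity}, $s\int wA\,\dd v\le w_0m_j(t_1)+7w_1$. Letting~$w$ tend to the Dirac mass at~$k$, we obtain~\eqref{drain}.

To prove~\eqref{push}, take $w=\psi^2$, where $\psi\ge0$ is continuous, has compact support in~$(r,R)$, and does not exceed the integrand in~\eqref{mu}. The function~$u$ takes all values in~$(r,R)$ between~$x_{j-1}$ and~$X$. By the Cauchy--Schwarz inequality, $F\ge\delta_j^{-1}(\int\psi\,\dd v)^2$, and by Jensen's inequality, $\int_{t_1}^{t_2}\delta_j^{-1}\dd t\ge s/\bar\delta$. Moreover, $w_0\int_{t_1}^{t_2}J_{j-1}\dd t\le w_0r\le w_1$. It now follows from~\eqref{identity} that
$$
\frac1{\bar\delta}\Bigl(\int\psi\,\dd v\Bigr)^2\le\int\psi^2(v)\Bigl(A(v)+\frac{7v}{s}\Bigr)\dd v\le\int\psi\,\dd v.
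$$
Thus $\int\psi\,\dd v\le\bar\delta$. The integrand in~\eqref{mu} is lower semicontinuous, so the supremum over~$\psi$ gives~\eqref{push}.
\end{proof}

\begin{lemma}\label{l-small}
Let $s\le T_0$, and let~$m$ be the mass at time~$t_1$ of the lobe~$I_j$ or of one of its neighbours. If $0<r<R\le\frac14$ and $|z(t_2,x)|\ge4R$ for some $x\in I_j(t_2)$, then $\Lambda=\log(R/r)$ satisfies the inequality
\begin{equation}\label{log}
s\Lambda^2/\bar\delta\le2\Lambda+M^2+2m/r.
\end{equation}
Consequently,
\begin{equation}\label{transfer}
\min\bigl\{1,\|z(t_2)\|_{L^\infty(I_j(t_2))}\bigr\}\le4m\exp\bigl(1+(M^2+4)\bar\delta/s\bigr).
\end{equation}
\end{lemma}

\begin{proof}
By symmetry, we can assume that $\sigma_j=1$ and that~$m$ is the mass of a lobe adjacent to~$x_{j-1}$. Define~$X(t)$ as above, now using Corollary~\ref{c-path}(b). Let $w(v)=v^{-2}$ on~$(r,R)$ and $w=0$ elsewhere, so that $w_0\le1/r$ and $w_1=\Lambda$. The function
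$$
E(t)=\int_{x_{j-1}}^X\Phi(z)\,\dd x+\Lambda(L-X)
$$
is continuous and takes values in~$[0,\Lambda]$. We have $|\beta|\le M$ wherever $w(z)\ne0$, and $w(z)z^2\le1$. Hence~\eqref{div-form} gives
$$
\dot E=\int_{x_{j-1}}^Xw(z)\,\p_xz\,(\p_xz-\beta z)\,\dd x-w_0J_{j-1}
\ge\frac{\Lambda^2}{2\delta_j}-\frac{M^2}{2}-\frac{J_{j-1}}{r}.
$$
Integration in time proves~\eqref{log}. To get~\eqref{transfer}, let~$4R$ be its left-hand side and let $r=m$. Then either $\log(R/r)\le1$, or~\eqref{log} implies that $\Lambda\le(M^2+4)\bar\delta/s$.
\end{proof}

We turn to the proof of the proposition. We may assume that $B\ge8K$. Set
$$
\tau=\frac{T}{5N},\qquad \ell=\frac{56}{N},\qquad c=\frac{28}{\tau},\qquad q=\exp(320\,\ell/\tau).
$$
The number $q\ge2$ does not depend on~$N$, and we take~$N$ so large that $64\,\ell q^2\le1$.

\medskip
{\it Step~1: Choice of time windows\/}. Let $[t_*,t_*+2N\tau]\subset[0,T]$, and let $i_1,\dots,i_N$ be integers between~$1$ and~$N$. Given $t_0\in[t_*,t_*+N\tau]$, denote by~$\bar\delta_j$ the mean of~$\delta_j$ over $[t_0+(i_j-1)\tau,t_0+i_j\tau]$. The average of~$\bar\delta_j$ with respect to~$t_0$ is at most $(N\tau)^{-1}\int_{t_*}^{t_*+2N\tau}\delta_j\,\dd t$. Since $\sum_j\delta_j\le1$, we can choose~$t_0$ so that
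\begin{equation}\label{widths}
\sum_{j=1}^N\bar\delta_j\le2.
\end{equation}
In Steps~2 and~3 we use this with $t_*=0$ and $i_j=j$, and we write
$$
t_j=t_0+j\tau,\qquad r_j=\max\{B,m_j(t_j)\}.
$$
Note that $r_1=B$. An index~$j$ is called {\it thin\/} if $\bar\delta_j\le\ell$, and {\it wide\/} otherwise.

\medskip
{\it Step~2: A thin lobe falls below its neighbour\/}. We claim that, if $j\ge2$ is thin and $r_j>B$, then
\begin{equation}\label{fall}
r_{j-1}\ge2r_j,\qquad\mu_{\sigma_j}(r_j,r_{j-1})\ge\ell.
\end{equation}
Assume that $\sigma_j=1$, and write $\mu=\mu_+$ and $m=r_j=m_j(t_j)$. Let~$\Theta$ be the closed set of those $t\in[t_{j-1},t_j]$ for which $\delta_j(t)\le8\ell$. Its complement in $[t_{j-1},t_j]$ has measure at most~$\tau/8$. At any time $t\in\Theta$, we can apply Lemma~\ref{l-large} with $R=q^2m_j(t)$.

Choose $t'\in\Theta\cap[t_{j-1}+\frac\tau4,t_{j-1}+\frac\tau2]$ and put $m'=m_j(t')\ge m$. The mean of~$\delta_j$ over $[t_{j-1},t']$ is at most~$4\ell$, so~\eqref{push} gives $\mu(r_{j-1},q^2m')\le4\ell$. If either of the inequalities in~\eqref{fall} is false, it follows that
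\begin{equation}\label{short}
\mu(2m,q^2m')\le5\ell.
\end{equation}
Let $n\ge1$ be the least integer such that $q^nm>m'$. For $0\le i<n$, put $\mu_i=\mu(q^{i+1}m,q^{i+2}m)$. By~\eqref{short}, $\sum_i\mu_i\le5\ell$. Averaging with respect to $\dd k/k$, we find $k_i\in[q^{i+1}m,q^{i+2}m]$ such that
$$
0<\frac{k_i}{A(k_i)+ck_i}\le\frac{\mu_i}{\log q}\le\frac1{2c}.
$$
Then $A(k_i)\ge\frac12(A(k_i)+ck_i)>0$, and the numbers $\tau_i=8k_i/A(k_i)$ satisfy
$$
\sum_{i<n}\tau_i\le\frac{16}{\log q}\sum_{i<n}\mu_i\le\frac\tau4.
$$
If $t\in\Theta$, $t-\tau_i\ge t_{j-1}$, and $m_j(t)\ge q^im$, then~\eqref{drain} with $k=k_i$ shows that
$$
m_j(t-\tau_i)\ge\tau_iA(k_i)-7k_i=k_i\ge q^{i+1}m.
$$
Starting from~$t_j$, we now move backwards in time. For $i=0,\dots,n-1$ in turn, we go back to the nearest point of~$\Theta$, and then by a further amount~$\tau_i$. The total time spent is at most $\frac\tau8+\frac\tau4<\frac\tau2$. We therefore stop at a time later than~$t'$, with a mass of at least $q^nm>m_j(t')$. This contradicts~\eqref{mass} and proves~\eqref{fall}.

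\medskip
{\it Step~3: Many lobes are bounded\/}. Call an interval $(p,p')$ {\it admissible\/} if $p'\ge2p$ and both numbers $\mu_\pm(p,p')$ are at least~$\ell$. For $r\ge B$, let $\Psi(r)$ be the largest number of disjoint admissible intervals contained in~$(B,r)$. This function is finite and non-decreasing, and $\Psi(r_1)=0$. It changes along the sequence~$r_j$, $j\ge2$, in the following way.

If $j$ is thin, then $r_j\le r_{j-1}$ by Step~2, so~$\Psi$ does not increase.

If $j\ge3$, both $j-1$ and~$j$ are thin, and $r_j>B$, then~\eqref{fall} holds for both indices. Since $\sigma_{j-1}=-\sigma_j$, the interval $(r_j,r_{j-2})$ is admissible. Hence
\begin{equation}\label{down}
\Psi(r_j)\le\Psi(r_{j-2})-1.
\end{equation}

If $j$ is wide and $r_j>r_{j-1}$, then~\eqref{push} on $[t_{j-1},t_j]$ gives $\mu_{\sigma_j}(r_{j-1},r_j/8)\le\bar\delta_j$. Consider a family of disjoint admissible intervals in~$(B,r_j)$. At most $\Psi(r_{j-1})$ of them lie in $(B,r_{j-1})$, at most $\bar\delta_j/\ell$ in $(r_{j-1},r_j/8)$, and at most three in $(r_j/8,r_j)$. Each of the others contains $r_{j-1}$ or~$r_j/8$. Thus, for every wide~$j$,
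\begin{equation}\label{up}
\Psi(r_j)\le\Psi(r_{j-1})+\bar\delta_j/\ell+5\le\Psi(r_{j-1})+6\bar\delta_j/\ell.
\end{equation}

By~\eqref{widths}, there are at most $2/\ell$ wide indices, and the increments in~\eqref{up} add up to at most~$12/\ell$. Let $j\ge3$ be odd and such that $r_j>B$. Then either the pair $\{j-1,j\}$ contains a wide index, or~\eqref{down} holds. These pairs are disjoint and $\Psi\ge0$, so there are at most $14/\ell=N/4$ such~$j$. Consequently, $r_j=B$ for at least~$N/4$ indices, and each of them satisfies $m_j(2N\tau)\le B$.

\medskip
{\it Step~4: One lobe is exponentially small\/}. Among these indices there is one, say~$j_0$, whose mean width over $[2N\tau,3N\tau]=[\frac{2T}5,\frac{3T}5]$ is at most~$4/N$. Suppose that $|z(t,x)|\ge1$ for some $t\in[\frac T2,\frac{3T}5]$ and $x\in I_{j_0}(t)$. Then~\eqref{log} on~$[\frac{2T}5,t]$, with $R=\frac14$ and $\Lambda=1$, gives $TN/80\le2+M^2+8eB$. This is false for large~$N$. Hence $|z|\le1$ and $|\beta|\le M$ on this lobe for $t\in[\frac T2,\frac{3T}5]$. By~\eqref{div-form} and Poincar\'e's inequality,
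$$
\frac{\dd}{\dd t}\int_{I_{j_0}}z^2\dd x\le-\int_{I_{j_0}}(\p_xz)^2\dd x+M^2\int_{I_{j_0}}z^2\dd x\le\bigl(M^2-\pi^2\delta_{j_0}^{-2}\bigr)\int_{I_{j_0}}z^2\dd x.
$$
The mean width over $[\frac T2,\frac{3T}5]$ is at most~$8/N$. Gronwall's and Jensen's inequalities now imply that, for large~$N$,
\begin{equation}\label{one-lobe}
m_{j_0}(3N\tau)\le e^{-2\alpha N^2},
\end{equation}
where $\alpha>0$ depends only on~$T$.

\medskip
{\it Step~5: All lobes are small\/}. Apply Step~1 with $t_*=3N\tau$ and $i_j=\max\{1,|j-j_0|\}$. Proceeding outwards from~$j_0$ in both directions, we use~\eqref{transfer} for each $j\ne j_0$ on its own window. We take for~$m$ the mass of the preceding lobe, which has already been estimated at the start of that window. By~\eqref{widths}, the product of all the factors in~\eqref{transfer} is at most
$$
(4e)^N\exp\bigl(2(M^2+4)/\tau\bigr)\le e^{CN},
$$
where $C$ does not depend on~$N$. In view of~\eqref{one-lobe}, when~$N$ is large, the right-hand side of~\eqref{transfer} is less than~$1$ at every stage, and so it bounds the mass of the lobe. All the windows end no later than $T-\tau$, whence $m_j(T-\tau)\le e^{CN-2\alpha N^2}$ for every~$j$. A last application of~\eqref{transfer}, on $[T-\tau,T]$ and with $m=m_j(T-\tau)$, gives~\eqref{rigidity} for large~$N$. \qed

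\subsection{Proof of Proposition~\ref{p-existence}}
\label{ss-existence}
Under Condition~(W), one sufficiently high arc imposes its sign on the whole interval.

\begin{lemma}\label{l-sign}
Let $A$ satisfy~{\rm(W)}. For any $\tau,\rho>0$ there is $\Xi(\tau,\rho)>0$ with the following property. If~$u$ solves~\eqref{1D}, \eqref{1D-BC} on $[s,s+\tau]$ with $g(t)=\xi\sin(\pi(t-s)/\tau)$, where $\|u(s)\|_{L^\infty}\le\rho$ and $|\xi|\ge\Xi$, then $\xi\,z(s+\tau,x)>0$ for $0<x<L$.
\end{lemma}

\begin{proof}
Let $s=0$ and $\xi>0$. We compare~$u$ with the solution corresponding to $g\equiv0$ and use the boundary gradient estimate for the latter. This gives a number~$\rho_1>0$, not depending on~$\xi$, such that
\begin{equation}\label{lower}
u\ge-\rho_1,\qquad z\ge-\rho_1x\qquad\mbox{for $\tau/4\le t\le\tau$}.
\end{equation}
Let $\e\in(0,L)$ be a small number, to be chosen below in terms of~$\rho_1$ and~$\tau$. Set $c=4L/\tau$, and let~$V$ solve the problem
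$$
V'(y)=A(V)+cV+c_0+Ky,\qquad V(0)=-\rho_1.
$$
Take $c_0$ so large that $V'\ge(K+1+\rho_1)/\e$ as long as $-\rho_1\le V\le K+1$. Since $V''=(A'(V)+c)V'+K$, the function~$V$ is increasing. It does not exceed the solution of~\eqref{wave} with $f=A$, the constant $c_0+KL$, and the same initial value. By~(W), it is therefore defined on~$[0,L]$, and $V\ge K+1$ on~$[\e,L]$.

For $t'\in[\frac\tau4,\frac\tau2]$, the function $V(x-L+c(t-t'))$ solves~\eqref{1D} with $-K$ in place of~$h$ in the triangle
$$
t'\le t\le t'+\tau/4,\qquad L-c(t-t')\le x\le L.
$$
It does not exceed~$u$ on the slanted side, by~\eqref{lower}, nor on the side $x=L$, provided that $\xi\ge\Xi:=\sqrt2\,(V(L)+K)$. Hence $u(t'+\frac\tau4,x)\ge V(x)$, and so
\begin{equation}\label{bulk}
z\ge1\quad\mbox{on $[\tau/2,3\tau/4]\times[\e,L]$}.
\end{equation}

On the remaining rectangle $[\frac\tau2,\frac{3\tau}4]\times[0,\e]$, we use the function
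$$
\zeta(t,x)=\frac{y+y^2}2-2\exp\Bigl(-\frac{t-\tau/2}{\e^2}\Bigr)\sin\frac{\pi y}2,\qquad y=\frac x\e.
$$
It satisfies $|\zeta|\le2$ and $\p_t\zeta-\p_x^2\zeta\le-\e^{-2}$, while $\p_x(A(\hat u+\zeta)-A(\hat u))=O(\e^{-1})$. Thus $\hat u+\zeta$ is a subsolution of~\eqref{1D} for small~$\e$. We have $\zeta=0$ at $x=0$, $\zeta\le1$ at $x=\e$, and $\zeta\le-x/\e$ at $t=\frac\tau2$. If $\e\le1/\rho_1$, then~\eqref{lower} and~\eqref{bulk} show that $\zeta\le z$ on the parabolic boundary. Hence, for small~$\e$ and $0<x\le\e$,
$$
z(3\tau/4,x)\ge y\bigl(\tfrac12-\pi e^{-\tau/(4\e^2)}\bigr)>0.
$$
So $z(\frac{3\tau}4)>0$ on~$(0,L]$. Since $g\ge0$, the strong maximum principle completes the proof.
\end{proof}

{\it Step~1: Preparation\/}. On $[0,T]$, let $g$ be the affine function going from $u_0(L)-\hat u(0,L)$ to zero. On $[T,2T]$, let it be a high positive arc. By Lemma~\ref{l-sign}, the function $z_*=z(2T)$ is positive in~$(0,L)$. It vanishes at both endpoints and does not depend on~$N$.

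\medskip
{\it Step~2: An injective map\/}. Put $n=N-1$ and $s_i=2T+iT/n$, and let~$\varphi_i$ be the corresponding arcs~\eqref{arcs}. Fix distinct points $y_1,\dots,y_n\in(0,L)$. For $\theta\in\R$ and $\xi\in\R^n$, let~$u$ be the solution of~\eqref{1D}, \eqref{1D-BC} on $[2T,6T]$ with
$$
u(2T)=\hat u(2T)+\theta z_*,\qquad g=\sum_{i=1}^n\xi_i\varphi_i.
$$
Define a continuous map of~$\R^{n+1}$ into itself by
$$
{\cal F}(\theta,\xi)=\bigl(\theta,z(6T,y_1),\dots,z(6T,y_n)\bigr).
$$
If $\xi\ne\xi'$ and ${\cal F}(\theta,\xi)={\cal F}(\theta,\xi')$, then the difference of the two solutions vanishes at time~$2T$ and has~$n$ interior zeros at time~$6T$. This contradicts Lemma~\ref{l-zeros}(a). Thus~$\cal F$ is injective, and by invariance of domain its image is open.

\medskip
{\it Step~3: A priori bound\/}. Let ${\cal F}(\theta,\xi)=(\theta,0)$ with $\theta\in[0,1]$. We show by induction that $|\xi_i|\le C_i$, where~$C_i$ may depend on~$n$, but not on~$\theta$. If this is known for the preceding indices, then the maximum principle gives a bound $\|u(s_{i-1})\|_{L^\infty}\le\rho_i$. Suppose that $|\xi_i|\ge C_i:=\Xi(T/n,\rho_i)$. Then $z(s_i)$ has no zeros in~$(0,L)$, by Lemma~\ref{l-sign}. Applying Lemma~\ref{l-zeros}(a) from the time~$s_i$, we see that $z(6T)$ has at most $n-i$ interior zeros. But it has at least~$n$ of them, a contradiction.

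\medskip
{\it Step~4: Conclusion\/}. Consider the set of $\theta\in[0,1]$ for which $(\theta,0)$ lies in the image of~$\cal F$. It contains zero, is relatively open by Step~2, and is closed by Step~3. It therefore contains $\theta=1$. The corresponding solution continues the one constructed in Step~1. By Lemma~\ref{l-zeros}(b), it has the required properties, with $B=5(K+\|u(2T)\|_{L^\infty})$. \qed

\subsection{Proof of Theorem~\ref{t-main}}
{\it Step~1: Proof of\/}~(a). Once the trajectory has been reached, we can follow it with zero control. It thus suffices to reach it at time~$7T$, where $T>0$ is small. Let $\e_0$ be the radius given by Proposition~\ref{p-local} for the interval $[6T,7T]$. We take $\eta\equiv0$ on~$[0,T]$, so that $z_0=u(T)-\hat u(T)\in C^2([0,1])$. Fix numbers $a<L'<a'<b'<L<b$.

If $a>0$, then $A$ satisfies~(W). Propositions~\ref{p-existence} and~\ref{p-rigidity}, with~$N$ large and time shifted by~$T$, give a solution $\hat u+z_1$ of~\eqref{1D} on $[T,6T]\times[0,L]$ such that
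$$
z_1(T)=z_0,\qquad z_1(t,0)=0,\qquad\|z_1(6T)\|_{L^\infty}\le\e_0.
$$
If $a=0$, we simply set $z_1=\psi(t)z_0$, where~$\psi$ is smooth, $\psi(T)=1$, and $\psi(6T)=0$. The reflection $x\mapsto1-x$ changes~$A$ into~$-A$, so property~(ii) provides a similar function~$z_2$ on $[T,6T]\times[L',1]$.

Let $0\le\chi\le1$ be a smooth function equal to~$1$ on~$[0,a']$ and to~$0$ on~$[b',1]$. Then
$$
u=\hat u+\chi z_1+(1-\chi)z_2
$$
solves the equation in~\eqref{PDE} on~$[T,6T]$, with a function~$\eta$ vanishing outside~$\Pi$. This control is bounded, because $z_i$, $\p_xz_i$, and $\p_tz_i-\p_x^2z_i$ are. Since $\|u(6T)-\hat u(6T)\|_{L^\infty}\le\e_0$, Proposition~\ref{p-local} brings the solution to~$\hat u(7T)$.

\medskip
{\it Step~2: Proof of\/}~(b). Let $f=\langle A,e\rangle$. By symmetry, we can assume that a solution of~\eqref{wave} blows up to~$+\infty$. After increasing~$c$, we have $c>0$, $f(v)+cv\to+\infty$ as $v\to+\infty$, and $\int^\infty(f(v)+cv)^{-1}\dd v<\infty$. Choose a ball~$O$, with centre~$x_*$, whose closure lies in $D\cap\{\langle x,e\rangle<a\}$. Choose also $u_0\in C_0^\infty(D)$ with $u_0(x_*)<\hat u(0,x_*)$.

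There is $v_1\ge\|u_0\|_{L^\infty}$ such that $f(v)+cv>f(v_1)+cv_1$ for all $v>v_1$. Equation~\eqref{wave} with $c_0=-f(v_1)-cv_1$ then has an increasing solution $V:(-\infty,0)\to(v_1,\infty)$ that tends to~$+\infty$ at zero. Its derivative is bounded below by a positive number~$p$ on $[\min_{\overline D}\langle x,e\rangle-a,0)$. Set $c'=c+\|h\|_{L^\infty}/p$. The function
$$
U(t,x)=V(\langle x,e\rangle-a+c't)
$$
satisfies $\p_tU+\diver A(U)-\Delta U=(c'-c)V'\ge h$ in the set $\{x\in D,\ \langle x,e\rangle<a-c't\}$, where every control vanishes. It dominates the initial and boundary data and is infinite on the moving part of the boundary. Hence $u\le U$ in this set.

It follows that $u\le C_1$ on $[0,T_1]\times\overline O$, where $C_1$ and~$T_1>0$ do not depend on the control. Let~$\bar u$ solve the uncontrolled equation in~$O$ with the boundary value~$C_1$. As its initial state, take a continuous function that dominates~$u_0$, equals~$u_0(x_*)$ at~$x_*$, and equals~$C_1$ on~$\p O$. Then $u\le\bar u$, and~$\bar u$ is continuous and independent of the control. Thus $u(T,x_*)\le\bar u(T,x_*)<\hat u(T,x_*)$ for all small~$T$. \qed

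\subsection{Proof of Theorem~\ref{t-multi}}
We shall use plane waves to travel to a large constant state and back. Near that state, the convection erases the memory of the initial condition.

\medskip
{\it Step~1: Reduction and choice of parameters\/}. We may assume that the diameter of~$D$ is less than~$\frac12$ and that $T=8\tau$ with $\tau\le\log2$. Let~$\e_0$ be the radius in Proposition~\ref{p-local} for the zero trajectory and the time~$\tau$. Take $\eta\equiv0$ on~$[0,\tau]$, and write $u_1=u(\tau)\in C^2(\overline D)$. It suffices to find a solution~$v$ of the unforced equation on $[\tau,7\tau]\times D$, with arbitrary bounded Dirichlet data, such that
$$
v(\tau)=u_1,\qquad\|v(7\tau)\|_{L^\infty}\le\e_0.
$$
Indeed, let $\chi\in C_0^\infty(D)$ be such that $0\le\chi\le1$ and $\chi=1$ near~$D_0$, and let~$\psi$ be smooth, with $\psi(\tau)=1$ and $\psi(7\tau)=0$. By interior regularity, $u=\chi v+(1-\chi)\psi(t)u_1$ solves~\eqref{PDE} with a bounded control vanishing outside~$\Pi$, and Proposition~\ref{p-local} applies to~$u(7\tau)$.

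Define $\rho$ and~$\e$ by the relations $\rho=C_d\tau^{-d/2}\|u_1\|_{L^1}$ and $4C_d\tau^{-d/2}|D|\,\e=\e_0$, where $|D|$ is the volume of~$D$. The increments $A(k+\e)-A(k)$ are unbounded, since otherwise~$A$ would grow at most linearly. Hence there are $u_*\in\R$ and a unit vector~$e'$ such that
\begin{equation}\label{H}
H:=\langle A(u_*+\e)-A(u_*),e'\rangle>2(\rho+8\e)/\tau.
\end{equation}

\medskip
{\it Step~2: Plane waves\/}. Let $k,k'\in\R$. The flux $\langle A(k'+\cdot),e\rangle$ satisfies~(W). Apply Theorem~\ref{t-main}(a) to it, with $\Pi=(\frac12,1)$, the initial state $k-k'$, and the zero trajectory. We restrict the solution to~$(0,\frac12)$, add~$k'$, and regard the result as a function of $\langle x,e\rangle+\mathrm{const}$. This gives a bounded solution of the unforced equation in a neighbourhood of~$\overline D$ that goes from the constant~$k$ to the constant~$k'$ in time~$\tau$.

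On $[\tau,2\tau]$, we give~$v$ the boundary values of the plane wave going from~$0$ to~$u_*$. By the $L^1$ contraction, $\|v(2\tau)-u_*\|_{L^1}\le\|u_1\|_{L^1}$. On $[2\tau,4\tau]$, we take the boundary value~$u_*$. The constant in~\eqref{smoothing} does not depend on the flux, so $|v-u_*|\le\rho$ on $[3\tau,4\tau]$.

\medskip
{\it Step~3: Erasing the initial state\/}. Let $f(k)=\langle A(u_*+k)-A(u_*),e'\rangle$. Let~$Y(t,y)$ solve the unforced one-dimensional equation on~$(0,1)$ with the flux~$f$, zero boundary values, and the initial state $\rho+\e$. It is positive, so it has a single lobe, and Lemma~\ref{l-large} applies to it with $\hat u\equiv0$ and $K=\e/2$. If $\max Y(\tau)\ge4\e$, then~\eqref{drain} on $[\frac\tau2,\tau]$, with $k=R=\e$, gives $\tau H/2\le\rho+8\e$. This contradicts~\eqref{H}, and hence $Y(\tau)\le4\e$. Comparing $v-u_*$ with $Y(t-3\tau,\langle x,e'\rangle+\mathrm{const})$, we obtain $v(4\tau)\le u_*+4\e$.

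On $[4\tau,5\tau]$, we take the boundary value $u_*+\e$. The upper bound just proved is preserved. The same argument applies to $u_*+\e-v$ with the flux $\langle A(u_*+\e)-A(u_*+\e-k),e'\rangle$, which also equals~$H$ at $k=\e$. It shows that $v(5\tau)\ge u_*-3\e$. Thus $|v(5\tau)-u_*|\le4\e$.

\medskip
{\it Step~4: Return to zero\/}. On $[5\tau,6\tau]$, we use the boundary values of the plane wave going from~$u_*$ to~$0$. By the $L^1$ contraction, $\|v(6\tau)\|_{L^1}\le4\e|D|$. Finally, we take zero boundary values on $[6\tau,7\tau]$. Inequality~\eqref{smoothing} gives $\|v(7\tau)\|_{L^\infty}\le\e_0$. \qed

\section{Appendix}

\subsection{Zeros of solutions of linear parabolic equations}
The following result is the Dirichlet case of Theorem~C in~\cite{angenent}.

\begin{proposition}\label{p-angenent}
Let $z\in C^{1,2}([t_1,t_2]\times[0,L])$ be a solution of the problem
$$
\p_tz-\p_x^2z+\beta_1\p_xz+\beta_0z=0,\qquad z(t,0)=z(t,L)=0,
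$$
where $\beta_0$, $\beta_1$, $\p_t\beta_1$, and~$\p_x\beta_1$ are bounded, and let $z(t_1)\not\equiv0$. Then, for $t>t_1$, the number $Z(t)$ of zeros of~$z(t)$ in~$[0,L]$ is finite and non-increasing. If $z(t)$ has a multiple zero, then $Z(t')>Z(t'')$ whenever $t'<t<t''$.
\end{proposition}

\subsection{Local exact controllability}
The next result is a standard consequence of the linear theory. We include the argument to make clear that it needs no growth condition.

\begin{proposition}\label{p-local}
Let $d\ge1$, $A\in C^2(\R,\R^d)$, and $T>0$, let $\Pi\subset D$ be open and non-empty, and let~$\hat u$ be a trajectory of~\eqref{PDE} on~$[0,T]$. There is $\e_0>0$, depending on~$\hat u$ only through its norm in~$\XX^\gamma$, with the following property. If $u_0\in C^2(\overline D)$ vanishes on~$\p D$ and $\|u_0-\hat u(0)\|_{L^\infty}\le\e_0$, then there is a bounded control vanishing outside~$\Pi$ for which $u(T)=\hat u(T)$.
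\end{proposition}

\begin{proof}
For $\zeta$ in the unit ball of $C([0,T]\times\overline D)$, consider the linear equation
$$
\p_tz-\Delta z+\langle A'(\hat u+\zeta),\nabla z\rangle+\Bigl\langle\int_0^1A''(\hat u+\theta\zeta)\,\dd\theta,\nabla\hat u\Bigr\rangle z=\eta,
$$
with zero boundary values and the initial state $z_0=u_0-\hat u(0)$. Its coefficients are bounded uniformly in~$\zeta$. By~\cite[Section~3]{DFGZ}, there is a control vanishing outside~$\Pi$ such that $z(T)=0$ and $\|\eta\|_{L^\infty}\le C\|z_0\|_{L^\infty}$, where~$C$ depends only on~$D$, $\Pi$, $T$, and the bounds for the coefficients. Assign to~$\zeta$ the set of all solutions obtained with such controls. This set is non-empty and convex, and by the maximum principle it lies in the unit ball when~$\e_0$ is small. The parabolic~$L^p$ estimates show that the resulting set-valued map has a closed graph and a relatively compact range. By Kakutani's theorem, it has a fixed point~$z$, and $u=\hat u+z$ is the required solution.
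\end{proof}

\begin{remark}\label{r-large}
Under the sign condition of~\cite{DS}, Theorem~2.1 of that paper brings any solution $\e_0$-close to any trajectory in a time that does not depend on the initial state. Together with Proposition~\ref{p-local}, it yields global exact controllability by a localised control in a large time, in any dimension and with no upper bound on the growth of the flux. This is the property asked for in the first open problem of~\cite{DS}.
\end{remark}

\end{document}
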